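# On complete transitions between the self-trapped states of the nonlinear Schrödinger equation under an arbitrarily weak perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional cubic Schrödinger equation in a box with Neumann walls and an arbitrary static potential, for instance a double well. The perturbation has one fixed shape, a point scatterer at a wall, and a time-dependent strength $f(t)$. We prove that for every $F>0$ any normalized state of finite energy is carried exactly into any other by a sufficiently long continuous pulse with $|f|<F$. In particular, the transition between two self-trapped states can be made complete and deterministic, and it has no threshold. The equation is not truncated, and the sign and size of the nonlinearity are arbitrary.

PACS numbers: 03.65, 05.45, 02.30.Yy

## I. Introduction

The nonlinear Schrödinger equation (NLS)

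$$i\psi_t=-\psi_{xx}+U(x)\psi+\lambda|\psi|^2\psi+V(x,t)\psi \tag{1}$$

is the standard model of a Bose–Einstein condensate in a trap and of light in a Kerr waveguide. If $U$ is a symmetric double well and the attraction is strong enough, the ground state of the unperturbed equation loses its symmetry. It is replaced by two self-trapped states that are mirror images of each other.

Elyutin and Rogovenko [1] asked whether a perturbation $V$ can take the system from one of these states completely into the other. They kept two modes and studied harmonic forcing and noise. They concluded that the transfer is only approximate and happens by chance, that it requires a strong perturbation in the harmonic case, and that the nonlinear system has no $\pi$-pulse.

For two-mode models, shaped pulses are now well understood [2]. For the full equation the question belongs to bilinear control theory. Exact control near a ground state was obtained in [3,4], and global exact control with a single profile is known for the linear equation [5]. The strongest global results for the NLS that we know are those of Nersesyan [6] and of Buffe, Duca and Robert [7]. Both give exact control on the circle in arbitrarily short time, for $U=0$, with five independently modulated profiles and no bound on their amplitudes. In [6] the nonlinearity must be repulsive or weakly attractive, and in [7] the end states belong to restricted classes. Approximate control with a static potential is obtained in [6] with three profiles, again with no bound on the amplitudes.

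Here we ask whether the complete transfer is possible in the full equation with a single profile and an arbitrarily small amplitude. We take $0<x<\pi$, Neumann walls, and

$$V(x,t)=f(t)W(x),\qquad W=\delta+w. \tag{2}$$

The real functions $U,w\in H^1(0,\pi)$ and the real number $\lambda$ are arbitrary, and $w=0$ is allowed. The term $\delta$ is a point scatterer at the left wall, so that $\psi_x(0,t)=f(t)\psi(0,t)$ and $\psi_x(\pi,t)=0$. All matrix elements of $V$ between the box modes are bounded by $C|f(t)|$.

**Theorem.** *For all $F>0$ and $M>0$ there is a time $T_0$ with the following property. Let $T\ge T_0$, and let $\phi_{\rm i},\phi_{\rm f}$ be states of unit $L^2$ norm whose $H^1$ norms are at most $M$. Then there is a real Hölder continuous function $f$ on $[0,T]$, with $f(0)=f(T)=0$ and $\max|f|<F$, such that the solution of Eqs. (1), (2) that starts at $\phi_{\rm i}$ equals $\phi_{\rm f}$ at time $T$.*

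Taking for $\phi_{\rm i}$ a self-trapped state and for $\phi_{\rm f}$ its mirror image gives the complete transfer. We know of no earlier global controllability theorem for the cubic equation with one profile, or with arbitrarily small amplitudes.

In finite dimensions, recurrence of the free motion together with a rank condition implies controllability [8]. We carry this scheme over to Eq. (1). The recurrence comes from the Gibbs measure [9,10], which lives on rough states. The main work is therefore to show that small bounded pulses reach an open set of equally rough states.

Section II sets up the equation. Section III proves recurrence under a constant perturbation. Section IV proves that a weak modulated perturbation reaches an open set. Section V combines the two, and Section VI discusses the result and its limits.

## II. The basic equations

We expand $\psi=\sum_{n\ge0}\psi_ne_n$, where $e_0=\pi^{-1/2}$ and $e_n=\varkappa\cos nx$ with $\varkappa=(2/\pi)^{1/2}$. States are identified with their even $2\pi$-periodic extensions. We write $\langle n\rangle=(1+n^2)^{1/2}$, $\|\psi\|_{H^s}^2=\sum\langle n\rangle^{2s}|\psi_n|^2$ and $(\xi,p)=\int_0^\pi\bar\xi p\,dx$. The projector on the modes $n\le N$ is $\Pi_N$. Operators and functionals are linear over the reals.

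With $\mathcal P=i\partial_t+\partial_x^2$ and $\delta=\sum e_n(0)e_n$, the equation reads

$$\mathcal P\psi=U\psi+\lambda|\psi|^2\psi+fW\psi,\qquad W\psi=\psi(0,t)\,\delta+w\psi. \tag{3}$$

If $\psi(t)$ solves it with $f(t)$, then $\bar\psi(T-t)$ solves it with $f(T-t)$.

The phase space $\Sigma$ is the set of states in $H^{1/4}$ of unit $L^2$ norm, with the topology of $H^{1/4}$. The states of finite energy form the dense connected subset $\Sigma^1=\Sigma\cap H^1$.

A *pulse* of duration $T$ is an element of $Y_T$, the closure of the real functions in $C_c^\infty(0,T)$ in the norm

$$\|f\|_Y=\|f\|_{H^{1/8}(\mathbb R)}+\|f\|_{C^{1/10}(\mathbb R)}.$$

It is *admissible* if $\max|f|<F$, and *smooth* if it belongs to $C_c^\infty(0,T)$. Concatenation and time reversal preserve both properties.

Solutions are sought in Bourgain's spaces, with the norms

$$\|\psi\|_{\sigma,b}^2=\sum_n\langle n\rangle^{2\sigma}\int\langle\tau+n^2\rangle^{2b}|\hat\psi_n(\tau)|^2d\tau,$$

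restricted to the time interval under study. Throughout, $\sigma$ is $0$ or $1/4$. We write $X^\sigma$ for the space with $b=17/32$ and $Z^\sigma$ for the one with $b=-7/16$. Then $X^\sigma\subset C_tH^\sigma$ and $L^2_tH^\sigma\subset Z^\sigma$. On an interval $[0,T]$ with $T\le1$ the following estimates are standard [11]:

$$\|\psi\|_{X^\sigma}\le C\|\psi|_{t=0}\|_{H^\sigma}+CT^{1/32}\|\mathcal P\psi\|_{Z^\sigma}, \tag{4}$$

$$\|p_1p_2\bar p_3\|_{Z^\sigma}\le C\sum_j\|p_j\|_{X^\sigma}\prod_{k\ne j}\|p_k\|_{X^0}. \tag{5}$$

If $\xi,p\in X^0$ and $\mathcal P\xi,\mathcal Pp\in Z^0$, then $(\xi,p)$ may be differentiated in time by the usual rule. This is seen by applying $\Pi_N$ and letting $N\to\infty$. We also use that multiplication on $H^s(\mathbb R)$, $0\le s<1/2$, is bounded for functions of bounded variation (BV) and for $C^\gamma$ functions with $\gamma>s$.

The point scatterer requires one more estimate. Related ones, for less singular profiles, are in [7].

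**Lemma 1.** *For functions $k,u,f$ of time,*

$$\|\psi(0,\cdot)\|_{H^{\sigma/2}}\le C\|\psi\|_{X^\sigma},\qquad \|k\delta\|_{Z^\sigma}\le C\|k\|_{H^{\sigma/2}}, \tag{6}$$

$$\|fu\delta\|_{Z^{1/4}}\le C\|f\|_Y\|u\|_{H^{1/8}}. \tag{7}$$

*Proof.* Put $R=\langle\tau\rangle^{1/2}$. The inequality $|\tau+n^2|\ge|n-|\tau|^{1/2}|\,(n+|\tau|^{1/2})$ has three consequences.

- (a) For $p>1/2$, the sum $\sum_n\langle\tau+n^2\rangle^{-p}$ is bounded in $\tau$.
- (b) For fixed $A$, only boundedly many $n$ satisfy $|\tau+n^2|\le AR$, and they have $\langle n\rangle\le CR$.
- (c) The sum of $\langle n\rangle^{1/2}\langle\tau+n^2\rangle^{-7/8}$ over $|\tau+n^2|>R$ is at most $CR^{-1/4}$.

For (c), use $|\tau+n^2|\ge3n^2/4$ when $n>2R$, and $|\tau+n^2|\ge cR\langle n-|\tau|^{1/2}\rangle$ for the remaining terms.

Since $\langle\tau\rangle^\sigma\le C\langle n\rangle^{2\sigma}\langle\tau+n^2\rangle^\sigma$, fact (a) gives $\sum_n\langle n\rangle^{-2\sigma}\langle\tau+n^2\rangle^{-17/16}\le C\langle\tau\rangle^{-\sigma}$. The first estimate in (6) follows by Cauchy–Schwarz. The second follows from (a) when $\sigma=0$. For $\sigma=1/4$ we have $\|k\delta\|_{Z^{1/4}}^2\le C\int m|\hat k|^2d\tau$, where by (b) and (c)

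$$m(\tau)=\sum_n\langle n\rangle^{1/2}\langle\tau+n^2\rangle^{-7/8}\le C\langle\tau\rangle^{1/4}.$$

To prove (7), split $fu=\sum f_ju_l$ into Littlewood–Paley pieces with frequencies of order $2^j$ and $2^l$.

The terms with $l>j$ form a paraproduct, whose $H^{1/8}$ norm is at most $C\|f\|_\infty\|u\|_{H^{1/8}}$. For $j/2<l\le j$ we have

$$\|f_ju_l\|_{H^{1/8}}\le C\,2^{j/8-j/10-l/8}\|f\|_Y\|u\|_{H^{1/8}},$$

which is summable over this range. Both parts are thus covered by (6).

Let $h$ be the sum of the terms with $l\le j/2$. In it a frequency $\tau$ of $f$ meets only frequencies $|y|\le AR$ of $u$, with a fixed $A\ge1$. By Cauchy–Schwarz,

$$\int m|\hat h|^2\le C\|u\|_{H^{1/8}}^2\int|\hat f(\tau)|^2\int_{|y|\le AR}m(\tau+y)\langle y\rangle^{-1/4}dy\,d\tau .$$

In the inner integral, each of the boundedly many $n$ with $|\tau+n^2|\le2AR$ contributes at most $CR^{1/2}$, because $7/8+1/4>1$. By (c) the others together contribute at most $CR^{3/4}R^{-1/4}$. So the inner integral is at most $C\langle\tau\rangle^{1/4}$, which proves (7). ∎

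The *$N$-mode system* is Eq. (3) with $\Pi_N$ applied to its right side and to the initial state.

**Lemma 2.** *Let $f$ be a pulse or a real BV function on $[0,T]$. For every initial state $\phi\in H^\sigma$, Eq. (3) has a unique solution in $X^\sigma$, and its $L^2$ norm is constant. The map $S_f:\phi\mapsto\psi(T)$ is a homeomorphism of $\Sigma$. Moreover:*

*(i) The solution depends smoothly on $(\phi,f)\in H^\sigma\times Y_T$. For $\sigma=0$, the space $Y_T$ may be replaced by $L^\infty(0,T)$.*

*(ii) Let $\phi_k\to\phi$ in $H^{1/4}$, and let $f_k\to f$ almost everywhere with bounded BV norms. Then the solutions converge in $X^{1/4}$. The same holds for the solutions of the $N_k$-mode systems if $N_k\to\infty$.*

*(iii) If $\phi\in\Sigma^1$ and $f$ is smooth, then $\psi(t)$ is bounded in $H^1$ and continuous in $H^{3/4}$, and $\psi(0,\cdot)\in C^{1/4}$.*

*Proof.* By Lemma 1, the map $\psi\mapsto fW\psi$ is bounded from $X^\sigma$ to $Z^\sigma$. Its norm is at most $C\|f\|_\infty$ for $\sigma=0$, and at most $C\|f\|_Y$ or $C\|f\|_{BV}$ for $\sigma=1/4$.

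By (4) and (5), the Duhamel map is then a contraction on a ball, for a time that depends only on $\|\phi\|_{L^2}$ and on this norm of $f$. For $\sigma=1/4$ one uses the norm $\|\psi\|_{X^0}+r^{-1}\|\psi\|_{X^{1/4}}$ with $r=1+\|\phi\|_{H^{1/4}}$. The $L^2$ norm is conserved because the potentials are real. Hence the step can be repeated, in both directions of time. The Duhamel map is polynomial in $(\psi,\bar\psi,f)$, which gives (i).

In (ii) the Duhamel maps are uniform contractions, so it suffices that they converge on each fixed $\psi$. This holds because $\Pi_N\to1$ strongly on $Z^{1/4}$, and because $f_ku\to fu$ in $H^{1/8}$ for every $u\in H^{1/8}$. The latter is true for $u\in H^{1/4}$ by interpolation with $L^2$, and in general by density.

For (iii), the $N$-mode system has the energy

$$E=\int|\psi_x|^2dx+E_{\rm pot},\qquad E_{\rm pot}=\int\Big(U|\psi|^2+\frac\lambda2|\psi|^4\Big)dx+f\,(\psi,W\psi), \tag{8}$$

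and $dE/dt=f'(\psi,W\psi)$. When $\|\psi\|_{L^2}\le1$,

$$|E_{\rm pot}|\le C(1+\|\psi\|_\infty^2),\qquad \|\psi\|_\infty^2\le C\|\psi\|_{L^2}\|\psi\|_{H^1}. \tag{9}$$

Gronwall's lemma bounds the $H^1$ norm uniformly in $N$, and (ii) passes the bound to the limit. Then $\psi_t$ is bounded in $H^{-1}$, so $\psi\in C^{1/2}_tL^2$. Interpolation gives the remaining claims. ∎

## III. The constant perturbation

Let $S_c(t)$ be the flow of Eq. (3) with $f$ equal to a constant $c$. We show that every open set returns to itself. The tool is the Gibbs measure [9], restricted to states of fixed norm (compare [10]). Only its finite-dimensional versions are needed.

**Proposition 1.** *For every nonempty open set $O\subset\Sigma$ and every $t>0$, there are $\phi\in O$ and an integer $k\ge1$ such that $S_c(kt)\phi\in O$.*

*Proof.* The $N$-mode system is Hamiltonian and conserves $E$ and the norm. It therefore preserves the probability measure $\mu_N$ on the unit sphere of $\mathbb C^{N+1}$ whose density is proportional to $e^{-E}$.

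Write $\psi_0=e^{i\theta}(1-\sum_{n=1}^N|\psi_n|^2)^{1/2}$. In these coordinates the surface measure is proportional to $d\theta\,d^2\psi_1\cdots d^2\psi_N$. Hence $\mu_N$ is proportional to $e^{-E_{\rm pot}}\nu_N$, where $\nu_N$ is defined as follows. The angle $\theta$ is uniform, and independently of it

$$\psi-\psi_0e_0=\Pi_N\Gamma,\qquad \Gamma=\sum_{n\ge1}\frac{\gamma_n}{n}e_n,$$

with independent standard complex Gaussians $\gamma_n$. The law is restricted to the event $\|\Pi_N\Gamma\|_{L^2}\le1$.

The function $\Gamma$ is a complex Brownian path minus its mean, so it belongs to $C^{1/4}$ and to $H^{1/3}$ almost surely. By Fernique's theorem [12], $\exp(\eta\|\Gamma\|_{C^{1/4}}^2)$ has finite expectation for some $\eta>0$. By Jensen's inequality the same bound holds for every $\Pi_N\Gamma$, since this is a conditional expectation of $\Gamma$.

The inequality $\|h\|_\infty\le C\|h\|_{L^2}^{1/3}\|h\|_{C^{1/4}}^{2/3}$ and (9) give $|E_{\rm pot}|\le C(1+\|\Pi_N\Gamma\|_{C^{1/4}}^{4/3})$. As $4/3<2$, we obtain

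$$\int e^{\pm E_{\rm pot}}d\nu_N\le C\quad\text{for all }N. \tag{10}$$

Choose in $O$ a cosine polynomial with a nonzero constant term. Let $Q\subset O$ be the intersection of $\Sigma$ with a small closed $H^{1/3}$ ball around it. The set $Q$ is compact in $\Sigma$.

The law of $\Gamma$ gives positive mass to every ball in the space of $H^{1/3}$ functions of zero mean, and $\Pi_N$ does not increase $H^{1/3}$ distances. So $\nu_N(Q)$ is bounded below for large $N$. By Cauchy–Schwarz and (10), $\mu_N(Q)\ge\nu_N(Q)^2/C^2\ge\rho>0$.

Among the preimages of $Q$ under the $N$-mode flow at the times $0,t,\dots,\lceil1/\rho\rceil t$, two must therefore intersect. Thus some $\phi_N\in Q$ is back in $Q$ at a time $k_Nt$ with $1\le k_N\le\lceil1/\rho\rceil$. Along a subsequence, $k_N=k$ and $\phi_N\to\phi\in Q$. Lemma 2(ii) gives $S_c(kt)\phi\in Q$. ∎

## IV. The modulated perturbation

The aim of this section is the following statement.

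**Proposition 2.** *For every $\phi\in\Sigma^1$ there are a smooth admissible pulse $f_0$, of some duration $T$, and open neighborhoods $O'$ of $\phi$ and $O$ of $S_{f_0}\phi$ in $\Sigma$, with the following property. Each state of $O'$ is carried to each state of $O$, up to a phase factor, by an admissible pulse of duration $T$.*

Adding a constant to $U$ only multiplies solutions by a phase factor. In this section we may therefore assume $\int_0^\pi U\,dx=-2\lambda$, so that $U+2\lambda|\psi|^2$ has zero mean at all times.

Let $\psi$ be the solution that starts at $\phi$ under a smooth pulse $f$, and let $u(t)=\psi(0,t)$. The derivative of $S_f\phi$ with respect to $f$ is $L_fg=p(T)$, where $p|_{t=0}=0$ and

$$\mathcal Pp-Bp-fWp=gW\psi,\qquad Bp=(U+2\lambda|\psi|^2)p+\lambda\psi^2\bar p. \tag{11}$$

As in Lemma 2, this equation is solvable in $X^\sigma$ for any right side in $Z^\sigma$, with a linear bound. Its propagators are isomorphisms of $H^\sigma$.

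The letter $\xi$ will denote a solution of the homogeneous equation (11) with data in $L^2$. One such solution is $i\psi$. Since $B$ and $W$ are symmetric for the form ${\rm Re}(\cdot,\cdot)$, the quantity ${\rm Re}(\xi,\psi)={\rm Im}(\xi,i\psi)$ is constant, and

$${\rm Im}(\xi(T),L_fg)=-\int_0^Tg\,{\rm Re}(\xi,W\psi)\,dt. \tag{12}$$

We show first that a solution is determined by its values at the wall, next that the response misses only finitely many directions, and last that a suitable $f$ removes these directions. The first step is a standard Carleman argument.

**Lemma 3.** *Let $\zeta\in X^0$ satisfy $|\mathcal P\zeta|\le C|\zeta|$ and $\zeta(0,t)=0$ on an open time interval. Then $\zeta=0$ there.*

*Proof.* Regard $\zeta$ as an even periodic function on the line. We have $\mathcal P(1_{x>0}\zeta)=1_{x>0}\mathcal P\zeta$. Indeed, for $\Pi_N\zeta$ the only boundary term is proportional to its value at $x=0$, and this tends to zero in $L^2$ by (6).

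Fix $t_0$ in the interval and put $\Lambda=\log(2+x)+K(t-t_0)^2$ and $\varphi=-\beta\Lambda$. The symmetric and antisymmetric parts of $e^\varphi\mathcal Pe^{-\varphi}$ are $\mathcal P+\varphi_x^2$ and $-i\varphi_t-2\varphi_x\partial_x-\varphi_{xx}$. Their commutator is

$$-4\partial_x\varphi_{xx}\partial_x+4\varphi_x^2\varphi_{xx}-\varphi_{xxxx}+\varphi_{tt},$$

and its first term is nonnegative. Hence, for test functions $z$ supported in $x>-1$,

$$\iint\Big[\frac{4\beta^3-6\beta}{(2+x)^4}-2\beta K\Big]e^{-2\beta\Lambda}|z|^2\le\iint e^{-2\beta\Lambda}|\mathcal Pz|^2. \tag{13}$$

For $\beta\ge1$, mollification and a cutoff at large $x$ extend (13) to $z=\chi(t)1_{x>0}\zeta$, where $\chi$ is a cutoff equal to $1$ near $t_0$. Here $|\mathcal Pz|\le C|z|+|\chi'\zeta|1_{x>0}$.

Take $K$ so large that $\Lambda\ge2$ wherever $\chi'\ne0$ and $x\ge0$. For large $\beta$, the term with $\beta^3$ absorbs all other contributions from the region $\Lambda<2$. What remains is

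$$\iint_{\Lambda<2}e^{-2\beta\Lambda}|z|^2\le C\beta e^{-4\beta}.$$

Letting $\beta\to\infty$ gives $z=0$ for $\Lambda<2$. Since $\log(2+\pi)<2$, this region contains the whole box for $t$ near $t_0$. ∎

In particular, when $f=0$ the function $u$ does not vanish identically on any interval.

**Lemma 4.** *Let $\phi\in\Sigma^1$, $f=0$ and $T=1$. Then the range of $L=L_0:Y_1\to H^{1/4}$ is closed and has finite codimension. Every continuous functional that vanishes on it is continuous in the $L^2$ norm.*

*Proof. Step 1: reduction to the free response.* Since $u\in C^{1/4}$, estimate (6) shows that $L$ extends to a bounded map from $H^{\sigma/2}$ to $H^\sigma$. The map $g\mapsto gw\psi$ is compact into $Z^\sigma$, because it is bounded into $L^2_tH^1$.

The operator $B:X^\sigma\to Z^\sigma$ is also compact. Its coefficients belong to $C_tH^{3/4}$, and $H^{3/4}$ acts on $H^\sigma$ by multiplication. So $B$ is a norm limit of finite sums of the operators

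$$p\mapsto\eta(t)\cos(jx)\,p\quad(j\ge1),\qquad p\mapsto\eta(t)\cos(jx)\,\bar p\quad(j\ge0),$$

with smooth $\eta$. The value $j=0$ is absent in the first family because of the zero mean.

These operators send the mode $n$ to the modes $|n\pm j|$, with the detunings $(n\pm j)^2-n^2$ and $(n\pm j)^2+n^2$ respectively. A detuning $\Omega$ gains a factor $\langle\Omega\rangle^{-7/16}$ in the norm from $X^\sigma$ to $Z^\sigma$. Hence their norms on the modes $n>N$ tend to zero. On finitely many modes they are compact by Rellich's theorem.

Consequently, up to a compact operator,

$$(Lg)_n=-i\,e_n(0)\,e^{-in^2}\int_0^1g\,u\,e^{in^2t}dt. \tag{14}$$

*Step 2: an approximate inverse.* Take $\chi\ge0$ in $C_c^\infty(0,1)$ with $\chi u\not\equiv0$. For $d=\sum d_me_m\in H^\sigma$ put

$$D(t)=\sum_md_me^{-im^2t},\qquad \mathcal Rd=\chi\,(\bar uD+u\bar D).$$

The function $\mathcal Rd$ is real, and $\mathcal R$ is bounded from $H^\sigma$ to $H^{\sigma/2}$. With $k_1=\chi|u|^2$ and $k_2=\chi u^2$, the integral in (14) for $g=\mathcal Rd$ is

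$$\hat k_1(0)\,d_n+\sum_{m\ne n}\hat k_1(m^2-n^2)\,d_m+\sum_m\hat k_2(-m^2-n^2)\,\bar d_m ,$$

and $\hat k_1(0)>0$.

For smooth $k_1,k_2$ the two sums define Hilbert–Schmidt operators on $H^\sigma$, since $|m^2-n^2|\ge m+n$ for $m\ne n$. In general their operator norms are bounded by the $C^{1/5}$ norms of $k_1,k_2$, and in these norms $k_1,k_2\in C^{1/4}$ are limits of smooth functions. So the sums are compact. Thus $L\mathcal R$ is Fredholm of index zero on both $L^2$ and $H^{1/4}$.

The kernel of $L\mathcal R$ in $H^{1/4}$ is contained in its kernel in $L^2$. By the equality of indices, the annihilator of its range in $H^{1/4}$ has dimension at most that of the annihilator of its range in $L^2$. The former contains the latter, so they coincide. A functional that vanishes on $L(Y_1)$ also vanishes on the range of $L\mathcal R$, because $\mathcal Rd$ is an $H^{1/8}$ limit of smooth pulses. This proves the last claim.

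*Step 3: bounded pulses.* The function $\mathcal Rd$ need not be bounded. We correct this by truncation, a familiar device in the theory of series with gaps [13].

Let $D_N$ be the part of $D$ with $N\le m<2N$, for dyadic $N$. An integer $l\ge1$ has $O(l^{1/36})$ representations as a sum of two squares. So on the circle

$$\|D_N\|_{L^4}^2\le CN^{1/36}\|D_N\|_{L^2}^2.$$

Fix $\epsilon>0$, and set $D_N$ to zero wherever its modulus exceeds $h_N=\epsilon^{-1}N^{1/36}\|D_N\|_{L^2}$. The $L^2$ error is at most $\|D_N\|_{L^4}^2/h_N\le C\epsilon\|D_N\|_{L^2}$. Then apply a smooth frequency cutoff that equals $1$ for $N^2\le|\tau|\le4N^2$ and vanishes outside $N^2/2\le|\tau|\le8N^2$. The result $D_N'$ satisfies

$$\|D_N-D_N'\|_{L^2}\le C\epsilon\|D_N\|_{L^2},\qquad \|D_N'\|_\infty\le Ch_N\le C\epsilon^{-1}(N^2)^{-1/9}\|d\|_{H^{1/4}}.$$

Thus $D'=d_0+\sum D_N'$ belongs to $C^{1/9}\cap H^{1/8}$. The function $g=\chi(\bar uD'+u\bar D')$ belongs to $Y_1$, and

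$$\|g\|_Y\le C_\epsilon\|d\|_{H^{1/4}},\qquad\|g-\mathcal Rd\|_{H^{1/8}}\le C\epsilon\|d\|_{H^{1/4}}. \tag{15}$$

By Step 2 there is a finite-dimensional space $\mathcal E$ such that every $y\in H^{1/4}$ has the form $y=L\mathcal Rd+e$, with $e\in\mathcal E$ and $\|d\|+\|e\|\le C\|y\|$. For small $\epsilon$, (15) gives $y=Lg+e+y'$ with $\|g\|_Y\le C'\|y\|$ and $\|y'\|\le\|y\|/2$. Iterating on $y'$ yields $H^{1/4}=L(Y_1)+\mathcal E$. Finally, a bounded operator between Banach spaces whose range has finite codimension has closed range. ∎

The next lemma is the key step. A weak probe at the frequency $n^2$ excites a fast wave, whose amplitude records the history of the solution at the wall. The later interference of this wave with the solution compares the values at the wall at two different times.

**Lemma 5.** *Let $\phi\in\Sigma^1$ and $\xi_0\in L^2$, with ${\rm Re}(\xi_0,\phi)=0$. Suppose that for every smooth admissible pulse of duration $1$, the solutions $\psi,\xi$ that start at $\phi,\xi_0$ satisfy ${\rm Re}(\xi,W\psi)=0$ almost everywhere. Then $\xi_0$ is a real multiple of $i\phi$.*

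*Proof.* Let $\psi,\xi$ now denote the solutions for $f=0$, and let $v(t)=\xi(0,t)$. By (6), $v\in L^2$, and the form $(\xi,W\psi)$ is bounded from $X^0\times X^0$ to $L^1(0,1)$. So we may differentiate the hypothesis at $f=0$ in a direction $g$. This gives

$${\rm Re}\,[(q,W\psi)+(\xi,Wp)]=0, \tag{16}$$

where $p$ and $q$ vanish at $t=0$ and solve

$$(\mathcal P-B)p=gW\psi,\qquad(\mathcal P-B)q=gW\xi+4\lambda\,{\rm Re}(\bar\psi\xi)\,p+2\lambda\psi\xi\bar p. \tag{17}$$

Take $g=he^{-in^2t}+\bar he^{in^2t}$ with a complex $h\in C_c^\infty(0,1)$, and put $y_n=e^{-in^2t}e_n(x)$. For $A\in L^2_{x,t}$ and $k\in L^2_t$, the following limits hold in $Z^0$ as $n\to\infty$:

$$Ae^{\pm in^2t}\to0,\qquad A\bar y_n\to0,\qquad Ay_n\to0\ \text{ if }\int_0^\pi A\,dx=0, \tag{18}$$

$$ke^{in^2t}\delta\to0,\qquad ke^{-in^2t}\delta-\varkappa ky_n\to0. \tag{19}$$

The expressions in (18) are bounded by $C\|A\|_{L^2}$. It therefore suffices to take $A=\eta(t)\cos jx$, and then the detunings tend to infinity. The squared norms in (19) are bounded by integrals of $|\hat k(\tau)|^2$ against

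$$\sum_j\langle\tau+n^2+j^2\rangle^{-7/8}\quad\text{and}\quad\sum_{j\ne n}\langle\tau-n^2+j^2\rangle^{-7/8}.$$

These sums are uniformly bounded and tend to zero for each $\tau$, so dominated convergence applies.

Define

$$\alpha(t)=-i\varkappa\int_0^thu\,dt',\qquad\beta(t)=-i\varkappa\int_0^thv\,dt'.$$

By (18) and (19), $(\mathcal P-B)(p-\alpha y_n)\to0$ in $Z^0$. Hence $p-\alpha y_n\to0$ in $X^0$.

The last two terms in the equation for $q$ then tend to zero in $Z^0$. This follows from (5) and (18), because ${\rm Re}(\bar\psi\xi)$ has zero mean at all times. In the same way as for $p$, we get $q-\beta y_n\to0$ in $X^0$.

Insert these approximations in (16). The terms with $w$ tend to zero in $L^1$ by the Riemann–Lebesgue lemma in $x$. We are left with

$${\rm Re}\,[(\bar u\beta+\bar v\alpha)e^{-in^2t}]\to0\quad\text{in }L^1(0,1).$$

Replacing $h$ by $ih$ gives the same for the imaginary part. Therefore $\bar u\beta+\bar v\alpha=0$ almost everywhere. Letting $h$ run through a countable dense set, we find

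$$\bar u(t)\,v(t')+\bar v(t)\,u(t')=0 \tag{20}$$

for almost all $t'<t$. Complex conjugation extends (20) to $t'>t$.

By Lemma 3, $u\not\equiv0$. Fixing a suitable $t$ in (20) shows that $v=zu$ with a constant $z$, and then (20) gives $z+\bar z=0$. So $\zeta=\xi-z\psi$ solves $\mathcal P\zeta=B\zeta$ and vanishes at the wall. By Lemma 3, $\zeta=0$. ∎

*Proof of Proposition 2.* We choose a reference pulse of maximal rank, as in Krener's argument and Coron's return method [14].

Consider smooth admissible pulses $f$ of any duration $T\ge1$ that vanish on $[0,1]$. The range of $L_f$ contains the image of $L(Y_1)$ under the propagator of (11) from time $1$ to time $T$. By Lemma 4, the space

$$\mathcal V_f=L_f(Y_T)+\mathbb R\,i\psi(T)$$

is therefore closed and has finite codimension. Moreover, every functional that annihilates it has the form ${\rm Im}(\xi(T),\cdot)$ with $\xi(T)\in L^2$.

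By (12), these functionals correspond exactly to the initial values of those $\xi$ for which

$${\rm Re}(\xi,\psi)=0,\qquad{\rm Re}(\xi,W\psi)=0\ \text{ almost everywhere on }(0,T).$$

Call this finite-dimensional space of initial values $\mathcal N_f$, and choose $f_0$ so that its dimension is minimal.

Appending another smooth admissible pulse to $f_0$ can only shrink $\mathcal N_{f_0}$, so it leaves this space unchanged. Hence, for each $\xi$ that starts in $\mathcal N_{f_0}$, the pair $\psi(T)\in\Sigma^1$, $\xi(T)$ satisfies the hypothesis of Lemma 5. It follows that $\xi(T)\in\mathbb R\,i\psi(T)$. Thus $\mathcal V_{f_0}$ is the whole tangent space $\{y:{\rm Re}(\psi(T),y)=0\}$ of $\Sigma$.

The smooth map

$$(\phi',g,\theta)\mapsto(\phi',\,e^{i\theta}S_{f_0+g}\phi'),\qquad\Sigma\times Y_T\times\mathbb R\to\Sigma\times\Sigma,$$

therefore has a surjective derivative at $(\phi,0,0)$. By Graves' theorem [15], a $C^1$ map between Banach spaces with a surjective derivative at a point sends neighborhoods of that point onto neighborhoods of its image. We apply this in charts, with $g$ so small that $f_0+g$ is admissible. ∎

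## V. The complete transfer

We now use recurrence to replace backward motion by forward motion.

**Proposition 3.** *Let $O\subset\Sigma$ be open and nonempty. Then the union of the sets $e^{i\theta}S_fO$, over all $\theta$ and all smooth admissible pulses $f$, is dense in $\Sigma$.*

*Proof.* The union is open. Let $\mathcal K$ be its closure. It is invariant under phase factors, and $S_f\mathcal K\subset\mathcal K$ for smooth admissible $f$. By Lemma 2(i) and (ii), the same inclusion holds for all admissible pulses, and for $S_c(t)$ with $|c|<F$ and $t\ge0$.

We claim that $S_c(-t)\mathcal K\subset\mathcal K$ as well. Let $\phi\in\mathcal K$ and $t>0$. Every neighborhood of $\phi$ contains a nonempty open subset of $\mathcal K$. By Proposition 1, this subset contains two points $\phi'$ and $\phi''=S_c(kt)\phi'$ with $k\ge1$. Then

$$S_c(-t)\phi''=S_c((k-1)t)\phi'\in\mathcal K.$$

Shrinking the neighborhood gives $S_c(-t)\phi\in\mathcal K$, as claimed.

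It follows that $S_f^{-1}\mathcal K\subset\mathcal K$ for step functions with $|f|<F$. By Lemma 2(ii) and time reversal, this extends to smooth admissible pulses.

Now let $\phi\in\mathcal K\cap\Sigma^1$. Proposition 2 gives a pulse $f_0$ and a neighborhood of $S_{f_0}\phi$ that lies in $\mathcal K$. Its preimage under $S_{f_0}$ is a neighborhood of $\phi$, and it also lies in $\mathcal K$. So $\mathcal K\cap\Sigma^1$ is open and closed in $\Sigma^1$. It is nonempty, because $\mathcal K$ has interior points. Since $\Sigma^1$ is connected and dense, $\mathcal K=\Sigma$. ∎

*Proof of the Theorem. Transfer up to a phase.* Proposition 2 at $\phi_{\rm i}$ gives an open set $O_1$, all of whose points can be reached from every state near $\phi_{\rm i}$. Proposition 2 at $\bar\phi_{\rm f}$, followed by time reversal, gives an open set $O_2$, from all of whose points every state near $\phi_{\rm f}$ can be reached. By Proposition 3, some smooth admissible pulse takes a point of $O_1$ into $O_2$. All three statements hold up to phase factors.

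Concatenating the three pulses, we carry any state near $\phi_{\rm i}$ to any state near $\phi_{\rm f}$, up to a phase and in one fixed time. The states with $H^1$ norm at most $M$ form a compact subset of $\Sigma$. So this time can be bounded by some $T_1(F,M)$ for all pairs of such states.

*Adjustment of the phase and the duration.* We need two normalized stationary states with different frequencies. Consider

$$\Phi''+k^2\Phi=(U+\lambda\Phi^2)\Phi,\qquad\Phi(0)=a,\qquad\Phi'(0)=0,$$

on the rectangle $1/2\le a\le1$, $|k-n|\le1/4$, where $n$ is a large integer. Variation of constants gives, uniformly on the rectangle,

$$\|\Phi\|_{L^2}^2=\frac{\pi a^2}2+O(1/n),\qquad\frac{\Phi'(\pi)}k=-a\sin k\pi+O(1/n).$$

Thus $\|\Phi\|_{L^2}^2-1$ has opposite signs on one pair of opposite sides, and $\Phi'(\pi)$ on the other pair. By the Poincaré–Miranda theorem they have a common zero. Two values of $n$ give normalized solutions $\Phi_je^{-i\omega_jt}$, $j=1,2$, of the unperturbed equation with $\omega_1\ne\omega_2$.

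Enlarge $M$ to include $\Phi_1$ and $\Phi_2$, and use the route $\phi_{\rm i}\to\Phi_1\to\Phi_2\to\phi_{\rm f}$. It takes a time $T'\le3T_1$. Insert pauses with $f=0$, of length $t_1$ at $\Phi_1$ and $t_2$ at $\Phi_2$, where $t_1+t_2=T-T'$. They multiply the final state by $e^{-i(\omega_1t_1+\omega_2t_2)}$. This factor takes every value on the unit circle once

$$T\ge T_0=3T_1+\frac{2\pi}{|\omega_1-\omega_2|}.$$

So the pauses can be chosen to make the final state exactly $\phi_{\rm f}$. ∎

## VI. Conclusions

The question of [1] was whether a perturbation can take the system completely from one self-trapped state to the other. For the full equation (1), (2) it can do so exactly, at any prescribed sufficiently late time, and with an arbitrarily small amplitude. A nonlinear $\pi$-pulse therefore exists. The threshold found in [1] concerns forcing at a single fixed frequency. Our result does not contradict it, but shows that it is not a property of the transition itself.

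The statement of [1] about weak noise also extends beyond two modes. Let $f$ be a bounded random signal whose law gives positive probability to every uniform neighborhood of every admissible pulse. By the Theorem and Lemma 2(i), at each time $T\ge T_0$ the state then lies in any given $L^2$ neighborhood of the opposite self-trapped state with positive probability.

Compared with [6,7], five profiles are replaced by one, unrestricted amplitudes by arbitrarily small ones, and $U=0$ by any $U\in H^1$, for every $\lambda$. The short times of those works are necessarily lost. For $F\le1$, the $L^2$ contraction estimate of Lemma 2, repeated over steps of fixed length, gives

$$\|\psi(t)-\Phi e^{-i\omega t}\|_{L^2}\le Fe^{C(1+t)}$$

for the solution that starts at a stationary state $\Phi$. A transfer to a physically different state thus takes a time at least $c\log(1/F)-C$, with $c>0$.

The result has three limitations. First, it is an existence theorem: it gives neither an explicit pulse nor an explicit upper bound on $T_0$. Second, the exact pulse is only shown to be Hölder continuous, and the intermediate states to lie in $H^{1/4}$. Smooth pulses, under which the energy stays finite, achieve any prescribed accuracy, since they are dense in $Y_T$. Third, the proof uses the cubic nonlinearity and a point scatterer at a Neumann wall, which couples with equal strength to all high modes. The Theorem therefore does not contain the results of [6,7], which concern the circle and allow higher powers. We do not know whether the complete transfer holds for a smooth profile, such as a uniform field, or on the whole line.
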